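# No coexistence in competing first-passage percolation with bounded passage times, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two infections compete on $\mathbb Z^d$, $d\ge2$. Their passage times are i.i.d., atomless, and bounded away from $0$ and $\infty$. We prove that if one infection is faster than the other by any factor $\lambda>1$, then almost surely only one of them grows without bound. This establishes the Häggström–Pemantle conjecture for this class of passage times in all dimensions, with no exceptional values of $\lambda$ and no assumption on the limit shape.

## 1. Introduction

A weak infection starts at $0\in\mathbb Z^d$ and a strong infection starts at $o\ne0$. The weak type crosses edges in i.i.d. times distributed as $w$, and the strong type in i.i.d. times distributed as $s$. Each site keeps the type that reaches it first and transmits only that type. A type *survives* if it infects infinitely many sites. *Coexistence* means that both types survive.

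Häggström and Pemantle [9] introduced the model with exponential times and conjectured that coexistence is possible exactly when the speeds are equal. Garet and Marchand [7] formulate the problem for general passage times. Ahlberg, Deijfen and Janson [2] proved this dichotomy on random graphs with finite variance degrees, and noted that the lattice problem was unresolved.

On $\mathbb Z^d$, coexistence is possible at equal speeds [6, 9, 11]. For unequal speeds, the best previous results are as follows.

- In every dimension, coexistence is impossible outside an unspecified countable set of speed ratios. This is due to Häggström and Pemantle [10] for exponential times and to Garet and Marchand [7] for general times.
- Ahlberg, Deijfen and Hoffman [1] settled the exponential model in the half-plane, with sources on the boundary.
- Amir, Elboim and Kozma [4] recently settled the exponential model on $\mathbb Z^2$. Their proof uses planarity and a recently announced strict convexity theorem for the limit shape. They plan an extension to general weights, and name $d\ge3$ as the most interesting open problem.

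For $d\ge3$, these results do not exclude coexistence at any specified speed ratio.

**Theorem 1.** *Let $d\ge2$. Suppose that $w$ and $s$ have atomless laws with compact support in $(0,\infty)$, and that $\lambda s$ is stochastically dominated by $w$ for some $\lambda>1$. Then coexistence has probability zero.*

Together with [6, 11], this gives the full dichotomy. Let $X$ be atomless with compact support in $(0,\infty)$, and let the passage times be $X/\lambda_1$ and $X/\lambda_2$. Then coexistence has positive probability for some pair of sources if and only if $\lambda_1=\lambda_2$.

The proof uses both bounds on the passage times. It does **not** settle the exponential model in $d\ge3$.

**Idea of the proof.** Let $\mu$ and $\nu$ be the time-constant norms of the weak and strong types. Suppose a strong path reaches $x$ at time $\tau$. If the weak type survives, then $\mu(x)$ is at most about $\tau$.

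Shrink the path in space and time by a factor $1-\rho$. It stays ahead of the weak type, because that type needs at most about $\rho\tau$ time to cross the displacement $\rho x$. The strong type can undo this displacement in about $\rho\tau/\lambda$, so it gains time. Starting to shrink at time $t$ costs $O(\rho t)$, while the gain at time $\Lambda t$ is of order $\rho\Lambda t$. Hence the delay that the strong type can afford should grow almost linearly in time. That is incompatible with survival of the weak type.

The lattice has no dilations. We imitate them by cutting short pieces out of paths and translating the subsequent weights, in a way that exactly preserves the law of the environment. We cannot know in advance which path will survive, so all paths are treated at once. A priority rule resolves their conflicts.

The priority rule uses the idea behind Blackwell's approachability theorem [5]. Removing slabs from an environment has been used to study monotonicity of passage times; compare [8].

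## 2. Set-up

Write $|\cdot|$ for the $\ell^1$ norm. By rescaling time, decreasing $\lambda$ and coupling the two laws, assume that
$$1<\lambda\le2,\qquad 1\le s,\qquad \lambda s\le w\le L.$$

Give each *directed* edge an independent copy of $(w,s)$. Let $\omega(x)$ be the vector of these pairs on the edges leaving $x$. An edge matters only from its first infected endpoint. Thus using directed edges changes neither the law of the competition nor the law of the passage times from a fixed source.

Let $D_w,D_s$ be the one-type passage times, and put $f(x)=D_w(0,x)$. The norms satisfy
$$|x|\le\nu(x)\le\mu(x)/\lambda,\qquad \mu(x)\le L|x|.$$

We use two known results.

**(F1)** (Kesten [12], Alexander [3]; see [7, Proposition 2.2].) For large $r$, with probability at least $1-\exp(-r^{1/20})$, every $x$ with $|x|\le r$ satisfies
$$|D_w(0,x)-\mu(x)|\le r^{3/5},\qquad |D_s(0,x)-\nu(x)|\le r^{3/5}.$$

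**(F2)** ([7, Theorem 1.5], with Borel–Cantelli.) Almost surely on the event that the weak type survives, for all large $\tau$, every site $x$ infected by time $\tau$ has $\mu(x)\le\tau+\tau^{3/5}$.

Let $\mathcal G_t$ be the event that the bounds in (F1) hold from every source $y$, for every integer $r\ge\log^{40}(t+|y|)$. A union bound gives $\mathbb P(\mathcal G_t^c)\le t^{-2}$ for large $t$.

### Clocks and safe paths

A *clock* is a continuous piecewise linear function $\phi$ with $\phi(0)=0$ and slopes in $[1/\lambda,\lambda]$. Consider a path $o=x_0,x_1,\dots$ whose $s$-weights have partial sums $\tau_k$. Call it *$\phi$-safe* if
$$\phi(\tau_k)\le f(x_k)\quad\text{for all }k.$$

Let $S$ be the set of endpoints of finite safe paths. For $x\in S$, let $T(x)$ be the least time of a safe path to $x$. For $x\notin S$, put $T(x)=\phi^{-1}(f(x))$. Then $\phi\circ T\le f$, and neighbours $x,y$ satisfy
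$$\phi(T(y))\le\phi(T(x))+w(x,y).\tag{1}$$
For $x\notin S$, this is the triangle inequality for $f$. For $x\in S$, extend a fastest safe path by the edge $(x,y)$. The clock advances by at most $\lambda s(x,y)\le w(x,y)$. Either the extension is safe, or $f(y)$ is smaller than the new clock value. Both cases give (1).

Every $y\in S\setminus\{o\}$ has a *parent* $x\in S$ with $T(y)=T(x)+s(x,y)$. This makes $S$ a tree. If $y\notin S$, then a $w$-geodesic from $0$ to $y$ avoids $S$, since a safe path could otherwise follow it to $y$.

Consequently, Dijkstra's algorithm explores the sites in increasing order of $T$. The next site, its value of $T$, its membership of $S$ and its parent are all determined by the vectors $\omega(x)$ at earlier sites. Ties have probability zero, apart from the two sources.

For the identity clock, this exploration is the competition process and $S$ is the final strong set. This is the usual coupling with one-type growth [7, 10].

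**Lemma 2.** *Let $\omega,\omega'$ be environments and $\phi$ a clock. Call a path from $o$ admissible if its $\omega'$-times satisfy $\phi(\tau'_k)\le f(x_k)$, where $f$ is computed in $\omega$. Suppose that every site with $\omega'(x)\ne\omega(x)$ is the endpoint of an admissible path. Then every endpoint of an admissible path is the endpoint of a $\phi$-safe path in $\omega'$.*

*Proof.* Let $T'(x)$ be the least time of an admissible path to $x$. Put $M=\phi\circ T'$ where such a path exists, and $M=f$ elsewhere. At the latter sites $\omega'=\omega$, so the proof of (1) gives $M(y)\le M(x)+w'(x,y)$ for all neighbours.

Since $M(0)=0$, it follows that $M\le f'$, where $f'$ is computed in $\omega'$. A fastest admissible path reaches each of its vertices at time $T'$. It is therefore safe in $\omega'$. ∎

### Delays

Let $r_t$ be $0$ on $[0,t]$, equal to $1$ on $[2t,\infty)$, and linear in between. For a large integer $\Lambda$, large $t$, and $|a|,|b|\le t^{0.9}$, define the clocks
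$$\phi_a(\tau)=\tau+a\,r_t(\tau),\qquad \phi_{a,b}(\tau)=\phi_a(\tau)+(b-a)\,r_{\Lambda t}(\tau).$$
Let $\mathcal A_t(a)$ and $\mathcal A_t(a,b)$ be the events that $S$ is infinite for these clocks. They decrease in $a$ and $b$, and
$$\mathcal A_t(a,b)\subset\mathcal A_{\Lambda t}(b)\qquad(a\ge0).\tag{2}$$
The event $\mathcal S=\mathcal A_t(0)$ is survival of the strong type.

## 3. A surviving strong type can afford any bounded delay

**Lemma 3.** *For every $a\ge0$, $\mathbb P(\mathcal A_t(a))\to\mathbb P(\mathcal S)$ as $t\to\infty$.*

*Proof.* The events $\mathcal A_t(a)$ increase in $t$. Call their union $\mathcal A(a)$. It suffices to find $g>0$ such that $\mathcal A(a)=\mathcal A(a+g)$ almost surely for each $a\ge0$.

Choose $q$ and $g\in(0,1)$ so that $\mathbb P(s\le q)>0$ and $\mathbb P(s\le q+g)$ is very small. Call an edge *light* if $s\le q+g$. By a union bound, almost surely for all large $n$, every self-avoiding $n$-step path from $o$ has at most $n/(20L)$ light edges.

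Fix $t$ and a finite set $Q$, and use the clock $\phi_a$. Let $U$ be independent and uniform on $[n,2n]$, and let $\omega^*$ be an independent environment. With $T'$ as in Lemma 2, construct $\omega'$ by the rule
$$\omega'(x)=\begin{cases}\omega^*(x)&\text{if }T'(x)\in[U-L,U],\\ \omega(x)&\text{otherwise.}\end{cases}$$
To do this, run the explorations of $f$ and $\phi_a\circ T'$ simultaneously. The choice at $x$ is made when either exploration first visits $x$, before either vector is read. Thus $\omega'$ has the law of $\omega$. For large $n$, the two environments agree on $Q$.

On $\mathcal A_t(a)$, choose an infinite ray $\gamma$ of the tree $S$, with times $\tau_k$. At most $2L+1$ of its edges start at a time in $[U-L,U+L]$. For large $n$, with probability at least $1/2$ over $U$, none of them is light. With a further probability bounded below, all of them have $s^*\le q$. Suppose both events occur.

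Induction along $\gamma$ gives $T'(\gamma_k)\le\tau_k$. Moreover, if $\gamma_k$ is resampled, then $\gamma_{k+1}$ is reached by time $\tau_{k+1}-g$. Indeed, if $\tau_k\le U+L$, the edge has been shortened by at least $g$. If $\tau_k>U+L$, the next vertex is reached by time $U+L\le\tau_{k+1}-1$.

Some vertex of $\gamma$ is resampled, because $T'(\gamma_k)$ tends to infinity with upward steps at most $L$. Take a fastest admissible path to the last resampled vertex, and then follow $\gamma$. This path is admissible for the clock $\tau+(a+g)r_{t'}(\tau)$ when $t'$ is large. So are the fastest paths to all resampled sites. Lemma 2 gives $\omega'\in\mathcal A(a+g)$.

Letting $n\to\infty$ and then $t\to\infty$, we obtain
$$\mathbb P(\mathcal A(a+g)\mid\omega|_Q)\ge c\,\mathbb P(\mathcal A(a)\mid\omega|_Q),$$
with $c>0$ independent of $Q$. Let $Q\uparrow\mathbb Z^d$ and apply Lévy's zero–one law. ∎

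## 4. Amplifying the delay

From now on, $C$, $C_0,\dots,C_4$, $C_*$ and $c_*$ denote positive constants depending only on $d,L,\lambda$. In particular, **they do not depend on $\Lambda$**.

**Proposition 4.** *For every sufficiently large integer $\Lambda$, there is a random variable $\Xi\ge1$, taking finitely many values, with the following property. Let $t$ be large, let $0\le a\le t^{0.8}$, and choose one of the cases*
$$\text{(I)}\quad B=\Xi,\quad H=\Lambda^4B;\qquad\qquad \text{(II)}\quad B=H=\Xi\lceil\log^{40}t\rceil.$$
*From $\omega$ and independent randomness that includes $B$, one can construct an environment $\omega'$ whose conditional law given $B$ is the law of $\omega$.*

*Moreover, for each $b\in[0,t^{0.8}]$ there is a random variable $X\in\{-C_*H,\,2c_*\Lambda B\}$ such that, for almost every $\omega\in\mathcal A_t(a,b)\cap\mathcal G_t$,*
$$\mathbb E[X\mid\omega]\ge c_*\Lambda\,\mathbb EB,\qquad \omega'\in\mathcal G_t\ \Longrightarrow\ \omega'\in\mathcal A_t(a-C_*H,\,b+X).$$

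We prove this in Sections 5–7.

*Proof of Theorem 1.* Put $\kappa=B/H$, which is $\Lambda^{-4}$ in case (I) and $1$ in case (II). Let $0\le a\le t^{0.7}$.

Apply Proposition 4 successively $n=\lfloor\kappa a/(2C_*\mathbb EB)\rfloor$ times, with fresh randomness each time. Start from $a_0=b_0=a$, and put
$$a_{j+1}=a_j-C_*H_j,\qquad b_{j+1}=b_j+X_j.$$
The parameter $a_j$ depends only on the earlier values of $B$. Hence every environment constructed has the original law. All of them lie in $\mathcal G_t$ except with probability at most $1/t$.

Suppose the first environment lies in $\mathcal A_t(a)$, and stop if a hypothesis of the proposition fails. The increments are bounded by a $\Lambda$-dependent multiple of $\mathbb EB$. In particular $b_j\le t^{0.8}$ for large $t$. By the maximal Azuma–Hoeffding inequality, outside a further event of probability $C'e^{-c'a/\mathbb EB}$, all $a_j,b_j$ are nonnegative and
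$$b_n\ge a+\tfrac12c_*\Lambda n\,\mathbb EB.$$
Here $c',C'$ do not depend on $a$ or $t$. With $c_1=c_*/(8C_*)$, inclusion (2) gives
$$\mathbb P\big(\mathcal A_{\Lambda t}((1+c_1\kappa\Lambda)a)\big)\ge\mathbb P(\mathcal A_t(a))-C'e^{-c'a/\mathbb EB}-1/t.\tag{3}$$
If $n=0$, this holds trivially after enlarging $C'$.

Fix $\Lambda$ so large that $c_1\Lambda\ge\Lambda^{0.9}$. Start from a large constant $a$ and a much larger $t$, and iterate (3).

First use case (I). The delay grows geometrically while $\log t$ grows linearly, so eventually $a\ge\log^{42}t$. Then use case (II). Each step now multiplies $a$ by at least $\Lambda^{0.9}$, so eventually $a\ge t^{2/3}$.

The sum of the errors is arbitrarily small if the initial $a$ and $t$ are large. By Lemma 3, for every $\epsilon>0$ there are arbitrarily large $t$ with
$$\mathbb P\big(\mathcal S\setminus\mathcal A_t(t^{2/3})\big)\le\epsilon.$$

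On $\mathcal A_t(t^{2/3})\cap\mathcal G_t$, a safe path reaches some site $x$ at a time $\tau\in[2t,3t]$, with $f(x)\ge\tau+t^{2/3}$. This path is also safe for the identity clock, so $x$ is infected by time $\tau$. But
$$\mu(x)\ge\tau+t^{2/3}-(4t)^{3/5}>\tau+\tau^{3/5}.$$
By (F2), the probability that this happens and the weak type survives tends to zero. Thus coexistence has probability at most $\epsilon$. ∎

## 5. Tracks and their priority

In the rest of the paper, $S$ and $T$ refer to the clock $\phi_a$. Its slopes are at least $1$, so (1) gives
$$T(y)\le T(x)+D_w(x,y),\qquad |T(x)-T(y)|\le L|x-y|.\tag{4}$$

### Parameters

Put $\varepsilon=\Lambda^{-2}$ and $\eta=\Lambda^{-4}$. We choose, in this order, a small $\delta$ with $1/\delta$ an integer, a large integer $R$, a large integer $N$, and a large multiple $\beta_*$ of $d/\varepsilon$. Finally, $t$ is taken large.

Let $A=2\Lambda^4/\delta$. For $1\le k\le RN$, put $\beta_k=\beta_*A^k$ in case (I), and multiply this by $\lceil\log^{40}t\rceil$ in case (II). Split these scales into $N$ consecutive *windows* of $R$ scales each.

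Choose $k$ at random. For now its law is uniform; we change this in the last paragraph of the proof. Write $\beta=\beta_k$, let $\bar\beta$ be the largest scale in its window, and set
$$B=\beta/\delta,\quad h=\delta t,\quad m=(\Lambda-5)/\delta,\quad t_i=3t+ih,\quad t_*=(\Lambda-1)t.$$
Then
$$m\beta=(\Lambda-5)B,\qquad (m+1)\varepsilon\beta\le B/\Lambda,\qquad \varepsilon A\beta=2\Lambda^2B.$$

On $\mathcal G_t$, if $|x|\le t^2$ and $|x-y|\le\Lambda^2B$, then
$$|D_w(x,y)-\mu(y-x)|\le H/\Lambda,\qquad |D_s(x,y)-\nu(y-x)|\le H/\Lambda.\tag{5}$$
In case (I) this follows from boundedness of the weights. In case (II) it follows from the definition of $\mathcal G_t$.

Choose independent *cut times* $\theta_i$, uniform on $[t_{i-1}+\sqrt t,\,t_i]$, for $1\le i\le m$. A site $x$ is in *period $i$* if exactly $i$ cut times are smaller than $T(x)$.

### Tracks

A *track* is a sequence $\pi=(o=x_0,\dots,x_n)$ in $S$ along which $T$ strictly increases, with $T(x_n)\le t_*$. A step that is not from a parent to its child is a *jump*. Jumps are allowed only from sites with $T>3t$. Let $\pi(\tau)$ be the last vertex of $\pi$ with $T\le\tau$.

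Fix an ordering of $\mathcal V=\{v\in(\varepsilon/d)\mathbb Z^d:|v|\le2\}$. A time $\tau$ is *straight* for $\pi$ if some $v\in\mathcal V$ satisfies
$$|\pi(\tau)-\pi(\tau-\beta')-\beta'v|\le\varepsilon\beta'\quad\text{for every scale $\beta'$ in the window.}$$
Let $v(\pi,\tau)$ be the first such $v$. If there is none, put $v(\pi,\tau)=*$. In sums, $*$ counts as $0$.

The *cost* of $\pi$ is
$$(\text{total length of its jumps})+\frac{\bar\beta}{\delta^3t}\operatorname{Leb}\{\tau\in[3t,T(x_n)]:\tau\text{ is not straight}\}.$$
A track is *cheap* if its cost is at most $\varepsilon\beta$. Cheapness does not depend on the cut times. For a cheap track, the non-straight times have measure at most $\delta^3t$. Also, for $\tau,\tau'\le T(x_n)$,
$$|\pi(\tau)-\pi(\tau')|\le|\tau-\tau'|+2\varepsilon\beta,\qquad 0\le\tau-T(\pi(\tau))\le L\varepsilon\beta.\tag{6}$$

### Labels

A track ending in period $i$ has the *label* $(\zeta_1,v_1,\dots,\zeta_i,v_i)$. Here $\zeta_j$ is $\pi(t_{j-1})$ rounded to the grid $\varepsilon t\mathbb Z^d$, and $v_j=v(\pi,\theta_j)$. The number of labels is bounded by some $K=K(d,\Lambda,\delta)$.

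Order labels of equal length lexicographically. Use any fixed order for $\zeta_j$. Given the preceding entries, put
$$e_j=h\sum_{l<j}v_l-\zeta_j,$$
and order the values of $v_j$ by increasing $\langle v_j,e_j\rangle$. Break ties by a fixed rule and put $*$ last.

The *shifts* of a label are $u_j=\beta(v_1+\dots+v_j)\in\mathbb Z^d$, with $u_0=0$. They satisfy $|u_j|\le2\Lambda B$. A track is *balanced* if its label contains no $*$ and
$$\mu(u_j)\le j\beta+C_0B\quad\text{for all }j\le i.\tag{7}$$

**Lemma 5.** *For a suitable $C_0$, the following holds. Fix $\omega$ such that*
$$\mu(x)\le T(x)+t\quad\text{for all }x\in S\text{ with }T(x)\le t_*.\tag{8}$$
*Fix $z\in S$ with $t_*-L\le T(z)\le t_*$. With probability at least $1-3\eta$ over $k$ and the cut times, there is a cheap balanced track $\pi$ to $z$ such that no track to $z$ of cost at most $2\Lambda^2B$ has a preceding label.*

*Proof.* **Step 1: the tree path to $z$ is cheap.** Parametrize this path by $T$ and interpolate linearly. Extend it to be constant outside $[0,T(z)]$, and call the result $\bar\gamma$. Then $|\bar\gamma'|\le1$. Put
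$$V_j(\tau)=\frac{\bar\gamma(\tau)-\bar\gamma(\tau-\beta_j)}{\beta_j}.$$
The Fourier multiplier taking $\bar\gamma'$ to $V_{j+1}-V_j$ has modulus at most $C\min\{1,\beta_{j+1}|\xi|,(\beta_j|\xi|)^{-1}\}$. The squares of these bounds have bounded sum over $j$. Plancherel's theorem gives
$$\sum_j\|V_{j+1}-V_j\|_{L^2}^2\le C\Lambda t.$$

If $\tau$ is not straight for a window, then $|V_{j+1}(\tau)-V_j(\tau)|\ge\varepsilon/(4R)$ for two consecutive scales in that window. So the measures of the non-straight sets, summed over all windows, total at most $CR^2\varepsilon^{-2}\Lambda t$.

For large $N$, all but a fraction $\eta$ of the windows therefore have non-straight measure at most $\varepsilon A^{-R}\delta^3t$. In these windows the tree path is cheap at every scale.

**Step 2: a gap in the costs.** Fix the window and the cut times. For each label, consider the least cost of a track to $z$ with that label. These at most $K$ numbers do not depend on the scale within the window.

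The $R$ intervals $(\varepsilon\beta,\varepsilon A\beta]$ are disjoint. If $R\ge K/\eta$, then with probability at least $1-\eta$ the chosen interval contains none of these numbers. In that case, every label attained at cost at most $2\Lambda^2B$ is attained by a cheap track.

**Step 3: the first label is balanced.** Fix $k$, and suppose the set $\mathcal P$ of cheap tracks to $z$ is nonempty. Let $\pi\in\mathcal P$ have the first label $(\zeta_j,v_j)_{j\le m}$.

Let $\mathcal P_i$ consist of the tracks in $\mathcal P$ whose labels begin with $(\zeta_1,v_1,\dots,\zeta_i)$. Both $\mathcal P_i$ and $e_i$ are determined by $\theta_1,\dots,\theta_{i-1}$. Write $\Delta_i\pi=\pi(t_i)-\pi(t_{i-1})$. By a fixed rule, choose $\pi_i\in\mathcal P_i$ minimizing $\langle\Delta_i\pi_i,e_i\rangle$.

Given the earlier cuts, $\theta_i$ is straight for $\pi_i$ except with probability $2\delta^2$. Averaging $(\pi_i(\tau)-\pi_i(\tau-\beta))/\beta$ over the range of $\theta_i$ gives
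$$\mathbb E[h\,v(\pi_i,\theta_i)\mid\theta_1,\dots,\theta_{i-1}]=\Delta_i\pi_i+O(\varepsilon h).$$
Set
$$Z_i=\langle h\,v(\pi_i,\theta_i)-\Delta_i\pi_i,\ e_i\rangle.$$
Since $|e_i|\le C\Lambda t$, the conditional means of the $Z_i$ have total absolute value at most $C\varepsilon\Lambda^2t^2=Ct^2$. Their conditional variances total at most $C\delta\Lambda^3t^4$.

Take $\delta$ small. By Doob's inequality and a union bound, with probability at least $1-\eta$, all partial sums of the $Z_i$ are at most $Ct^2$ and each $\theta_i$ is straight for $\pi_i$.

On this event, the ordering gives $v_i\ne*$ and $\langle v_i,e_i\rangle\le\langle v(\pi_i,\theta_i),e_i\rangle$. Since $\pi\in\mathcal P_i$, the choice of $\pi_i$ then gives
$$\langle hv_i-\Delta_i\pi,e_i\rangle\le Z_i.$$
Put $y_i=h\sum_{j\le i}v_j-\pi(t_i)$. We have $|y_0|\le Ct$ and $y_{i-1}=e_i+O(\varepsilon t)$, so
$$\|y_i\|_2^2-\|y_{i-1}\|_2^2\le2Z_i+C\varepsilon th+Ch^2.$$
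Summing yields $|y_i|\le Ct$. By (8),
$$\mu(u_i)=\frac\beta h\,\mu(\pi(t_i)+y_i)\le\frac\beta h(t_i+Ct)\le i\beta+C_0B.$$
Combining the three steps proves the lemma. ∎

Balance is used through the following inequality. Suppose $\omega\in\mathcal G_t$, the shift $u_i$ satisfies (7), and $p\in S$ has $T(p)\le t_*$. By (4) and (5), for $0\le\alpha\le1$,
$$\begin{aligned}T(p)-i\beta+(1-\alpha)\nu(u_i)&\le T(p)-\alpha\mu(u_i)+C_0B\\&\le\min\{T(p),T(p-\alpha u_i)\}+CH.\end{aligned}\tag{9}$$
Here and below, points are rounded to the lattice when necessary.

## 6. The coupling

We call the sites of the new environment *slots*. Each slot will be filled with one vector.

A path from $o$ that visits $y_j$ at time $\tau_j$ is *$M$-timely* if
$$\phi_{a-M}(\tau_j)\le\phi_a(T(y_j))\quad\text{for all }j.$$
When $T(y_j)\ge2t$, this says simply that $\tau_j\le T(y_j)+M$. Apart from initial tree segments, we only need to check it in that range.

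Using (9) with $\alpha=1$, fix $C_2\ge1$ with the following property.

**(T)** If $p,u_i$ are as in (9) and $T(p)>3t$, then any visit within distance $B$ of $p-u_i$, made by time $T(p)-i\beta+B$, is $C_2H$-timely.

We explore $\omega$ in increasing order of $T$, up to time $t_*$, filling slots as we go. The rules use two notions.

**Live tracks.** Call the intervals $[\theta_j-\beta,\ \theta_j+2L\varepsilon\beta]$ *gaps*. Consider a cheap balanced track ending at $x$ in period $i$, at the moment the exploration reaches $x$. Give edges leaving filled slots their assigned $s$-weights, and give all other edges weight $L$.

A *certificate* for the track is a $C_2H$-timely path, in these weights, that reaches $x-u_i$ by time
$$T(x)-i\beta+\begin{cases}B&\text{if $T(x)$ lies in a gap},\\ C_1(i+1)\varepsilon\beta&\text{otherwise.}\end{cases}\tag{10}$$
For large $\Lambda$, the second allowance is at most $B/2$. A certificate remains valid as more slots are filled. The track is *live* if each of its initial segments, including itself, had a certificate when its endpoint was reached.

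**Covered sites.** A site $y$ is *covered* if the following holds with $\sigma=\min\{T(y),t_*\}$. There is a live track ending at some $x$ in period $i$, with $T(x)\le\sigma$. There is also a chain
$$y_0=x-u_i,\ y_1,\dots,y_n=y,\qquad n\le C_3\Lambda,\quad |y_{j+1}-y_j|\le C_3B,$$
such that, for every $j\le n$,
$$T(x)-i\beta+\sum_{l<j}\nu(y_{l+1}-y_l)\le\min\{T(y_j),\sigma\}+C_3H.\tag{11}$$

**The rules.** When the exploration reaches $x$, apply the first applicable rule below. Only then read $\omega(x)$.

1. If $T(x)\le3t$, *keep* $\omega(x)$: put it in slot $x$.
2. Suppose a live track ends at $x$, in period $i$, and $T(x)$ is outside the gaps. Take the first label among such tracks. *Move* $\omega(x)$ to slot $x-u_i$ if both of the following hold:
   - that slot is empty;
   - no live track with a preceding label ends at an earlier site of period $i$ within distance $\Lambda^2B$ of $x$.
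3. If $x$ is covered, or slot $x$ is already filled, discard $\omega(x)$.
4. Otherwise keep $\omega(x)$.

When the exploration stops, consider each live track whose endpoint $x$ has $T(x)\ge t_*-L$. Its *tube* is the set of sites within distance $B$ of the segment $[x-u_m,x]$. Keep the vector of every unexplored site that has an empty slot and lies in no tube. Fill each remaining slot $y$ with $\omega^*(y)$, where $\omega^*$ is an independent environment. This defines $\omega'$.

All decisions use only vectors already read. Indeed, a certificate at $x$ ends by time $T(x)+B$, so its timeliness at unexplored sites is automatic. Likewise, (11) uses $T$ only up to time $\sigma$.

Thus each slot receives a different vector, chosen before that vector is read. It follows that **conditionally on $k$ and the cut times, $\omega'$ has the law of $\omega$**.

For the next three lemmas, assume $\omega\in\mathcal G_t$.

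**Lemma 6.** *For a suitable $C_3$, if a live track $\pi$ ends at $x$ in period $i$ and $T(x)>3t$, then every site $y$ within distance $B$ of $[x-u_i,x]$ is covered.*

*Proof.* Let $p_0=\pi(\min\{T(y),T(x)\})$. By (4) and (6), $T(x)-T(p_0)\le C\Lambda B$. So $p_0$ is in period $i'\in\{i-1,i\}$, and it is the endpoint of a live track.

Let $p_0,\dots,p_n=x$ be positions of $\pi$ at times at most $B$ apart, with $n\le C\Lambda$. Begin the chain with
$$p_0-u_{i'},\ p_0-u_i,\ p_1-u_i,\ \dots,\ x-u_i.$$
Continue along the segment, in steps of length about $B$, to a point $x-\alpha u_i$ nearest to $y$. Then step to $y$.

By (5), $\nu(p_{j+1}-p_j)$ is at most $T(p_{j+1})-T(p_j)+H/\Lambda$, plus $L$ times the length of the intervening jumps. Hence the left side of (11) at $p_j-u_i$ is at most
$$T(p_j)-i\beta+CH.$$
At a point $x-\alpha'u_i$ of the segment it is at most
$$T(x)-i\beta+(1-\alpha')\nu(u_i)+CH.$$
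By (9) and (4), it is therefore at most $T+CH$ at every point of the chain. At the last point it is at most $\min\{T(x),T(y)\}+CH$. Since it increases along the chain, (11) follows. ∎

Call a site *changed* if its slot was not filled by keeping.

**Lemma 7.** *Suppose also that $\omega'\in\mathcal G_t$. Every changed site $y$ satisfies $3t<T(y)\le t_*+C\Lambda B$ and is the endpoint of a $C_4H$-timely path in $\omega'$.*

*Proof.* The bounds on $T(y)$ follow from the rules and (4). A slot filled by a move is reached by the certificate for that move.

Every other changed site is covered, by rule 3 or Lemma 6. Follow the certificate to the start of its chain, and join successive points by $s'$-geodesics. By (5), (10) and (11), each $y_j$ is reached by time $T(y_j)+CH$. Each geodesic has duration and length at most $CB$, so (4) gives timeliness at its intermediate vertices. ∎

**Lemma 8.** *For a suitable $C_1$, the track $\pi$ given by Lemma 5 is live.*

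*Proof.* We first show that $\pi$ has priority near each of its vertices.

**(P)** If $p$ is a vertex of $\pi$ in period $i$, then no live track whose label precedes the period-$i$ label of $\pi$ ends at a site $p'$ of period $i$ with $T(p')\le T(p)$ and $|p-p'|\le\Lambda^2B$.

Suppose such a track exists. Then $i\ge1$. Follow it, jump to $p$ if necessary, and continue along $\pi$. The resulting track to $z$ has a label preceding that of $\pi$. Its cost is at most
$$2\varepsilon\beta+\Lambda^2B+\frac{\bar\beta}{\delta^3t}(L\Lambda^2B+\bar\beta)\le2\Lambda^2B$$
for large $t$. This contradicts Lemma 5 and proves (P).

We now construct certificates by induction along $\pi$. Up to time $3t$, the tree path is itself a certificate. Let $x$ be a later vertex, in period $i$, and suppose all earlier initial segments are live.

*Claim.* Let $p$ be an earlier vertex of $\pi$ in period $i$, outside the gaps, with $T(p)>3t$. Either $\omega(p)$ was moved to $p-u_i$, or that slot was filled by a move in an earlier period.

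By (P), rule 2 moves $\omega(p)$ to $p-u_i$ unless the slot is occupied. This site is covered by Lemma 6 and has $T>3t$, so it was not filled by keeping.

Suppose it was filled by moving the vector of an earlier site $p'$ of period $i$. The label used at $p'$ has a different shift from that of $\pi$, and $|p-p'|\le4\Lambda B$. By (P), this label comes after that of $\pi$.

Since $T(p')$ is outside the gaps, (6) shows that $\pi(T(p'))$ is in period $i$. By (4) and (6), it lies within $C\Lambda B\le\Lambda^2B$ of $p'$. The live initial segment of $\pi$ ending there would have prevented the move at $p'$. This proves the claim.

*Case 1: $T(x)$ is in a gap.* Extend the certificate of the last vertex before that gap by a shortest lattice path to $x-u_i$. This takes time at most $C\beta=C\delta B$. So (10) holds for small $\delta$, and (T) gives timeliness.

*Case 2: $T(x)$ is outside the gaps.* Let $p_0,\dots,p_n=x$ be the vertices of $\pi$ so far that lie in period $i$, outside the gaps and after time $3t$. They are consecutive. We can reach $p_0-u_i$ by time
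$$T(p_0)-i\beta+C_1i\varepsilon\beta+C\varepsilon\beta.\tag{12}$$

For $i=0$, use the tree path. For $i\ge1$, let $p$ be the last vertex before the $i$th gap. Its certificate reaches $p-u_{i-1}$ by time $\theta_i-i\beta+C_1i\varepsilon\beta$. Straightness at $\theta_i$ and (6) give
$$|(p_0-u_i)-(p-u_{i-1})|=|p_0-p-\beta v_i|\le C\varepsilon\beta.$$
A shortest lattice path between these two sites proves (12).

Some slot $p_l-u_i$, with $l<n$, may have been filled in an earlier period $j<i$. If so, start instead from the last such slot. The certificate for that move reaches it by time
$$\theta_{j+1}-(j+1)\beta+C_1(j+1)\varepsilon\beta\le\theta_i-i\beta+C_1i\varepsilon\beta.$$
Going on to $p_{l+1}-u_i$ takes time at most $L\varepsilon\beta$.

Now follow $\pi-u_i$. By the claim, each remaining tree step has its original weight. Replacing the jumps by lattice paths costs at most $L\varepsilon\beta$ in total. We therefore reach $x-u_i$ by time
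$$T(x)-i\beta+C_1i\varepsilon\beta+C\varepsilon\beta,$$
where $C$ does not depend on $C_1$. Choose $C_1\ge C$. Then (10) holds. The same bound holds at the intermediate vertices $p_l$, so (T) shows that all added visits are timely. ∎

## 7. Proof of Proposition 4

Fix $\omega\in\mathcal A_t(a,b)\cap\mathcal G_t$. All assertions about survival in $\omega'$ are made on the event $\omega'\in\mathcal G_t$.

The paths in Lemma 7 end before time $\Lambda t$. Hence, if $C_*\ge C_4$, the hypothesis of Lemma 2 holds for each clock $\phi_{a-C_*H,\,b'}$. To prove survival for such a clock, it suffices to find one unbounded admissible path.

**The loss is always bounded.** Let $\gamma$ be an infinite ray of the tree for $\phi_{a,b}$, chosen as a function of $\omega$. If it contains changed vertices, use Lemma 7 to reach the last one, and then follow $\gamma$.

The subsequent arrival times increase by at most $M=C_4H+L$. For $\tau\ge2t$,
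$$\phi_{a-2M,\,b-2M}(\tau+M)=\phi_{a,b}(\tau+M)-2M\le\phi_{a,b}(\tau).$$
Thus, for a suitable $C_*$,
$$\omega'\in\mathcal A_t(a-C_*H,\,b-C_*H).\tag{13}$$
This argument is valid for all $0\le b\le t^{0.9}$.

We next show that, with high conditional probability,
$$\omega'\in\mathcal A_t(a-C_*H,\,b+2c_*\Lambda B).\tag{14}$$

**The gain when (8) fails.** Some $x\in S$ has $T(x)\le t_*$ and $\mu(x)>T(x)+t$. Continue its tree path through the points
$$\big(\sqrt{\mu(x)}+n\big)^2\,\frac{x}{\mu(x)},\qquad n\ge1,$$
joining them by $s$-geodesics. On $\mathcal G_t$, each vertex $y$ of the continuation is reached by time
$$T(x)+\frac{2}{1+\lambda}\big(\mu(y)-\mu(x)\big)+C\sqrt{\mu(y)}\le(1-c')\mu(y).$$
Here $c'>0$ may depend on $\Lambda$, and we used $t\le\mu(x)\le L\Lambda t$.

Also $\mu(y)\ge t/2$ and $f(y)\ge\mu(y)-|y|^{3/5}$. So $\omega\in\mathcal A_t(a,t^{0.9})$ for large $t$. Applying (13) with $t^{0.9}$ in place of $b$ gives (14).

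**The gain when (8) holds.** The clocks $\phi_a$ and $\phi_{a,b}$ agree up to time $\Lambda t$. Let $z$ be the last vertex of $\gamma$ reached by time $t_*$. By Lemmas 5 and 8, with probability at least $1-3\eta$ it is the endpoint of a live track. Assume this occurs. In particular, $z$ lies in a tube.

Let $y$ be the last vertex of $\gamma$ that lies in a tube or whose slot was filled by a move. Its original arrival time is at least $t_*-L$, and all later vertices of $\gamma$ are kept.

Every slot filled by a move is reached by a certificate by time
$$t_*-m\beta+B.\tag{15}$$
If $y$ is such a slot, use that certificate.

Otherwise $y$ lies in the tube around some segment $[x-u_m,x]$. Form a route along this segment, from $x-u_m$ to a point nearest $y$. Use $s^*$-geodesics between at most $C\Lambda$ points spaced at most $B/(2L)$ apart. These geodesics stay in the tube. Finish with a shortest lattice path to $y$, which takes time at most $CB$ in any environment.

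The site $y$ and the tube were determined without using $\omega^*$. By (F1), if $\beta_*$ is large, then with probability at least $1-\eta$ each of these geodesics takes at most the $\nu$-length of its displacement plus $B/\Lambda$.

By Lemma 6 and the final filling rule, no site of the tube is kept. Each of its slots therefore holds either its $\omega^*$-vector or a moved vector. If the geodesics meet a slot filled by a move, join the route at the last such slot, using its certificate. If not, join it at $x-u_m$, using the certificate of the track.

In either case, (10) and (15) show that the part of the route near $x-\alpha u_m$ is reached by time
$$t_*-m\beta+(1-\alpha)\nu(u_m)+CB.$$
The resulting path is $CH$-timely by (9). By (7), it reaches $y$ by time
$$t_*-m\beta+\frac{\mu(u_m)}\lambda+CB\le t_*-\Big(1-\frac1\lambda\Big)(\Lambda-5)B+CB.$$
This last bound also holds when $y$ was reached directly by (15).

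Continue along $\gamma$. For a suitable $c_*>0$ and large $\Lambda$, all subsequent arrival times decrease by at least $G=4c_*\Lambda B$. Clock slopes are at least $1/2$, so
$$\phi_{a,\,b+G/2}(\tau-G)\le\phi_{a,b}(\tau).$$
After enlarging $C_*$ if necessary, Lemma 2 gives (14).

**Averaging over the scale.** Put $X=2c_*\Lambda B$ if (8) fails or if both favourable events above occur. Otherwise put $X=-C_*H$. By (13) and (14), the implication in Proposition 4 holds.

For uniform $k$, since $H/B\le\Lambda^4=1/\eta$,
$$\mathbb E_{\rm unif}[X/B\mid\omega]\ge2c_*\Lambda(1-4\eta)-4C_*\ge c_*\Lambda$$
when $\Lambda$ is large.

Finally, choose $k$ with probability proportional to $1/\beta_k$, and let $\Xi=\beta_*A^k/\delta$. This law does not depend on $t$. Under it,
$$\mathbb E[X\mid\omega]=\mathbb EB\cdot\mathbb E_{\rm unif}[X/B\mid\omega]\ge c_*\Lambda\,\mathbb EB.$$
This proves Proposition 4 and completes the proof of Theorem 1. ∎
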